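\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{propo}{Proposition}[section]
\newtheorem{rema}{Remark}[section]
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\A}{{\cal A}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\ep}{\epsilon}
\newcommand{\proof}{\noindent{\em Proof.\ }}
\newcommand{\eproof}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}

\begin{document}

\begin{center}
{\Large {\bf Circuit depth and residual energy in chiral topological states}}

\vspace{0.5cm}
Claude. Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}
We determine how closely a unitary circuit of depth $D$ can approach the ground state of a two-dimensional free-fermion insulator or superconductor with nonzero Chern number. We prove that the energy density left above the ground state is at least of order $D^{-2}$, up to a power of $\log D$. The gates may be interacting and non-uniform, and need not conserve charge. For periodic Chern insulators we construct circuits that leave $O(D^{-2})$, so the depth needed to reach energy density $\ep$ is $\ep^{-1/2}$ up to logarithms. We also bound the fidelity per site, and the energy left by any local evolution of given duration. The proof turns a circuit that does too well into a finite system whose equilibrium state has right- and left-movers at different temperatures. The Bernard--Doyon energy current of such a state is incompatible with equilibrium.

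\section{Introduction}

Chiral topological states are common targets for quantum simulators and for variational circuits \cite{ZKC}. They are prepared from a simple initial state by a local unitary process, and the process is always finite. One then asks how the error decreases as the process is made longer. In a large system the natural measure of error is the energy density above the ground state. Preparing independent patches leaves an energy density of order $1/D$ at depth $D$. On the other side, correlations vanish outside the light cone, but this only forces an error exponentially small in $D$, since correlations in the target state decay exponentially.

In this paper we show that the answer is a power law with exponent $2$. The argument has an interpretation in non-equilibrium conformal field theory. Bernard and Doyon \cite{BD} showed that joining two critical half-lines produces a steady state in which right- and left-movers are separately thermal, at temperatures $T_l$ and $T_r$, and that this state carries the energy current $\frac{\pi c}{12}(T_l^2-T_r^2)$. A strip of a chiral material has its right- and left-movers on opposite edges. We show that a shallow circuit of small residual energy would allow one edge to be held at zero temperature inside a true Gibbs state. A current would then cross a finite system in equilibrium, which is impossible.

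Several earlier works bear on the question. For systems with anyons, exact preparation takes a time linear in the size \cite{BHV}, and Tikku and Kim \cite{TK} proved for the toric code that energy density $\ep$ requires depth $\ep^{-1/2+o(1)}$. A Chern insulator has no anyons, so these arguments do not apply. Its Chern number is conserved by free evolutions \cite{CCB,DR}, and with a conserved charge the Hall conductance excludes commuting Hamiltonians \cite{KF,ZLB}. Without symmetry, Sopenko \cite{Sop} proved that the phase is non-trivial when the Chern number is not a multiple of $48$. None of these results on chiral states gives a rate. The closest work we know is that of Yu and Gao \cite{YG}, who determine the optimal depth for preparing free-fermion topological states on a torus. Their lower bound allows interacting gates, but it is a light-cone bound for exact preparation.

The use of energy currents to exclude commuting Hamiltonians goes back to Kitaev \cite[Appendix D]{Kit}. It was developed by Kapustin and Spodyneiko \cite{KS1,KS2}, under assumptions on thermal states in the two-dimensional case. We need a version without such assumptions, which tolerates a constant error per light cone and works in a region barely larger than the light cone. These last two requirements produce the exponent $2$.

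Section \ref{sectresults} summarizes the results and Section \ref{sectheur} explains the argument informally. Section \ref{sectalg} sets up the framework. The two-temperature state is studied in Section \ref{secttwo}, and Section \ref{sectreduce} shows how to reduce a small error to a negligible one. The bounds are derived in Section \ref{sectbounds} and discussed in Section \ref{sectdisc}. The matching circuits are built in Appendix \ref{appcircuit}.

\section{Overview of results}\label{sectresults}

Let $H$ be a gapped, finite-range, quadratic fermion Hamiltonian on $\Z^2$, possibly disordered, with ground state $\omega$ and Chern number $\nu\neq0$. Let $\varphi$ be obtained from a pure product state by $D\geq2$ layers of arbitrary parity-preserving nearest-neighbour gates. Our main result is that the energy density of $\varphi$ above the ground state obeys
\begin{equation}\label{main}
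 e(\varphi)\geq \frac{c}{D^2(\log D)^{54}},
\end{equation}
where $c>0$ depends only on $H$. The bound is local. For large $D$, every square of side $3D(\log D)^{27}$ contains a mean number of quasi-particles bounded below by an absolute constant. We have not tried to optimize the logarithms.

For a translation-invariant Chern insulator there are circuits with $e(\varphi)\leq C/D^2$. The least depth that reaches energy density $\ep$ is therefore
\[
 D(\ep)=\ep^{-1/2+o(1)}\qquad(\ep\to0).
\]

The same local statement controls the fidelity ${\cal F}_L$ between the restrictions of $\varphi$ and $\omega$ to an $L\times L$ square:
\[
 {\cal F}_L\leq 2\exp\Big(-\frac{c\,L^2}{D^2(\log D)^{54}}\Big).
\]
Even a fidelity that is an inverse power of $L$ thus requires a depth linear in $L$, up to logarithms.

The lower bounds use only that $\varphi$ is locally determined by commuting projections. They hold equally for quantum cellular automata, and for circuits applied to states such as that of the toric code. In continuous time, any bounded local driving of duration $t$ leaves an energy density at least $c\,t^{-2}(\log t)^{-56}$. The precise statements are Propositions \ref{propomain}, \ref{propotime} and \ref{propoupper}.

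\section{Heuristics: two temperatures in equilibrium}\label{sectheur}

This section only motivates the constructions, and the proofs do not rely on it.

\subsection{Physical description}

Give each quasi-particle at height $y$ an energy $f(y)$, where $f$ equals $1$ on a wide horizontal strip and decreases slowly to $0$ on both sides. This is Luttinger's gravitational potential \cite{Lut}. At a low temperature $T$ the strip is empty, and quasi-particles drift along the two slopes in opposite directions. Each slope carries an energy current of magnitude $\pi|\nu|T^2/24$, the conformal value for central charge $|\nu|/2$. The two currents cancel, as they must in a finite sample in equilibrium.

Suppose now that a circuit prepares $\omega$. It maps the on-site projections of the product state to commuting local projections that fix $\omega$. Add to the Hamiltonian a penalty for violating these, in the upper half of the sample only. The penalty removes the thermal excitations from the upper slope. It has an edge of its own, but no current flows there because its terms commute. We obtain the state of \cite{BD} with $T_l=T$ and $T_r=0$, and a net current $\pi\nu T^2/24$ crosses a vertical line that divides the sample in two.

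\subsection{Accuracy}

A light cone contains of the order of $D^2$ modes, and the temperature must be low enough to overcome their entropy. The current is then an inverse power of $D$, so the argument needs a very accurate circuit. We are only given a small constant error per light cone. However, to first order this error is a sum of local terms, and it can be cancelled by a bounded number of layers of gates of size $O(D)$. This squares the error and multiplies the range by a constant. After $O(\log\log D)$ repetitions the error is negligible, while the range has grown only by a power of $\log D$.

\section{Free fermions and states of finite range}\label{sectalg}

\subsection{The algebra and the Chern number}

Each site of $\Z^2$ carries $2d$ Majorana operators $\gamma_a=\gamma_a^*$, with $\{\gamma_a,\gamma_b\}=\delta_{ab}$. The label $a$ has a position $(x_a,y_a)$, and $a\in X$ means that this position lies in $X$. Distances are taken in the sup norm, and $X^{+R}$ is the $R$-neighbourhood of $X$. We write $\A$ for the $C^*$-algebra of all the $\gamma_a$, $\A_X$ for that of a region, and $\tau$ for the tracial state. Even operators commute with operators of disjoint support.

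The Hamiltonian of a region is $H_X=\frac12\sum_{a,b\in X}h_{ab}\gamma_a\gamma_b$. The matrix $h=h^*=-\bar h$ is bounded, has finite range, and has no spectrum in $(-\Delta,\Delta)$ for some $\Delta>0$. Its positive spectral projection $P$ satisfies $\bar P=1-P$ and, by the Combes--Thomas estimate \cite{CT},
\begin{equation}\label{decay}
 |P_{ab}|\leq Ce^{-\mu|a-b|}.
\end{equation}
From now on, positive constants $C,c$ depend only on $H$ and may change from line to line. The quasi-particle annihilators $\psi_a=\sum_bP_{ab}\gamma_b$ obey
\[
 \{\psi_a,\psi_b^*\}=P_{ab},\quad \{\psi_a,\psi_b\}=0,\quad
 \gamma_a=\psi_a+\psi_a^*,\quad \psi_a=\sum_bP_{ab}\psi_b,\quad \|\psi_a\|\leq1 .
\]
The ground state $\omega$ is given by the vector $\Omega$ with $\psi_a\Omega=0$ for all $a$. We put $N_X=\sum_{a\in X}\psi_a^*\psi_a$. For even $A\in\A_X$ we have
\begin{equation}\label{comm}
 [\psi_a,A]\in\A_X,\qquad \|[\psi_a,A]\|\leq2\|A\|\sum_{b\in X}|P_{ab}| .
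\end{equation}
For a state $\rho$ we write $\|A\|_\rho=\rho(A^*A)^{1/2}$. Then $|\rho(A^*B)|\leq\|A\|_\rho\|B\|_\rho$ and $\|AB\|_\rho\leq\|A\|\,\|B\|_\rho$.

Let $\theta$ and $\chi_k$ be the indicator functions of $x<0$ and of $y\geq k$, and set
\[
 {\cal K}_k=i[P\chi_kP,P\theta P]=i\big(P\theta\bar P\chi_kP-P\chi_k\bar P\theta P\big).
\]
The kernel of $P\theta\bar P=[P,\theta]\bar P$ decays away from the line $x=0$, and that of $P\chi_k\bar P$ away from the line $y=k$. Hence, with $z_k=(0,k)$,
\begin{equation}\label{kernel}
 |({\cal K}_k)_{ab}|\leq Ce^{-c|a-z_k|-c|b-z_k|}.
\end{equation}
The Chern number is $\nu=2\pi\,\Tr\,{\cal K}_k$. It is an integer, independent of the positions of the two lines \cite[Appendix C]{Kit}. For a charge-conserving $H$ it is, up to sign, twice the Chern number of the filled bands. We assume throughout that $\nu\neq0$. Nothing below depends on the choice of origin.

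\subsection{States of finite range}

We say that a state $\varphi$ has {\em range} $R$, a non-negative integer, if there are commuting even projections $p_r\in\A_{\{r\}^{+R}}$, $r\in\Z^2$, such that $\varphi(p_r)=1$ and
\begin{equation}\label{range}
 p_{X^{+R}}\,A\,p_{X^{+R}}=\varphi(A)\,p_{X^{+R}}
\end{equation}
for every square $X$ and every even $A\in\A_X$. Here $p_Y=\prod_{r\in Y}p_r$. This is the local topological order condition of \cite{BHM}.

A state of range $R$ has every larger range. A pure product state, with a vector of definite parity at each site, has range $0$. Suppose that $\alpha$ is a parity-preserving automorphism with $\alpha^{\pm1}(\A_X)\subset\A_{X^{+D}}$ for all $X$. If $\varphi$ has range $R$, then $\varphi\circ\alpha$ has range $R+D$, with projections $\alpha^{-1}(p_r)$. In particular, a circuit of depth $D$ applied to a product state gives a state of range $D$.

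Given a state of range $R\geq1$, we divide the lattice into {\em blocks} $[t]=Rt+[0,R)^2$, $t\in\Z^2$. We write $[t]_m$ for the union of the blocks $[u]$ with $|u-t|\leq m$, and
\[
 n_t=1-p_{[t]}\in\A_{[t]_1}.
\]
These are commuting projections with $\varphi(n_t)=0$. The number $\|n_t\Omega\|$ measures the error near the block $[t]$.

\subsection{Approximate vacuum projections}

We need a substitute for $p_Y$ adapted to $\omega$. For finite $Y$ let
\[
 F_Y=\sum_{S}(-1)^{|S|}\psi_S^*\psi_S ,
\]
where $S$ runs over the sets of labels in $Y$ and $\psi_S$ is the product of the $\psi_a$, $a\in S$, in some order.

\begin{propo}\label{propoF}
Let $X,Y,Y'$ be finite. With $\ep_R=Ce^{-\mu R/2}$, the following hold.

(1) $0\leq F_Y\leq1$, $F_Y\Omega=\Omega$, $1-F_Y\leq N_Y$, and $1-F_{Y\cup Y'}\leq(1-F_Y)+(1-F_{Y'})$.

(2) $\psi_aF_Y=F_Y\sum_{b\notin Y}P_{ab}\psi_b$. Equivalently, $[\psi_a,F_Y]=-F_Y\sum_{b\in Y}P_{ab}\psi_b$.

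(3) There is an even positive contraction $\tilde F\in\A_{Y^{+R}}$ with $\|F_Y-\tilde F\|\leq|Y|\ep_R$.

(4) If $A\in\A_X$ is even and $X^{+R}\subset Y$, then $\|AF_Y\|\leq\|A\Omega\|+|X|\ep_R\|A\|$.
\end{propo}

\proof
Let $\zeta_a$ be canonical annihilators, one for each label, acting on their Fock space. Setting $\psi_a=\sum_bP_{ab}\zeta_b$ gives a representation of $\A$. The Fock space over the range of $P$ is an invariant subspace. It carries the ground-state representation, which is faithful, and on it $\zeta_a$ acts as $\psi_a$. Therefore $F_Y$ is the compression to this subspace of the projection
\[
 \Pi_Y=\prod_{a\in Y}(1-\zeta_a^*\zeta_a)=\sum_S(-1)^{|S|}\zeta_S^*\zeta_S .
\]
Statements (1) and (2) follow by compressing the corresponding relations for $\Pi_Y$.

For (3) and (4) we use a standard averaging. Consider anticommuting self-adjoint unitaries $\xi_i$ and an even operator $A$ in the algebra they generate. The map $A\mapsto\frac12(A+\xi_iA\xi_i)$ removes the monomials containing $\xi_i$ and moves $A$ by $\frac12\|[\xi_i,A]\|$. These maps are commuting positive contractions. So $A$ lies within $\sum_{i\notin I}\|[\xi_i,A]\|$ of an even operator built from the $\xi_i$ with $i\in I$, which is a positive contraction if $A$ is one.

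Applied to $F_Y$ and the generators $\sqrt2\gamma_a$, this gives (3), by (2) and \eqref{decay}. For (4) take the generators $\xi=\zeta_b+\zeta_b^*$ and $\xi=i(\zeta_b-\zeta_b^*)$. Their anticommutators with $\gamma_a$ are numbers of modulus at most $2|P_{ab}|$. The operator $\xi-\sum_{a\in X}\{\xi,\gamma_a\}\gamma_a$ commutes with $A$, so $\|[\xi,A]\|\leq4\|A\|\sum_{a\in X}|P_{ab}|$. Thus $A$ lies within $\frac12|X|\ep_R\|A\|$ of an operator $A'$ built from the modes $\zeta_b$ with $b\in Y$. For it, $\|A'\Pi_Y\|=\|A'\Omega\|$. Since $\|AF_Y\|\leq\|A\Pi_Y\|$, (4) follows.
\eproof

\section{The two-temperature state and its energy current}\label{secttwo}

\subsection{Definition and proposition}

Let $K=\lceil(\log R)^2\rceil$. This section proves the following.

\begin{propo}\label{proponogo}
For $R$ large enough, no state of range $R$ satisfies
\begin{equation}\label{accurate}
 \|n_t\Omega\|\leq e^{-(\log R)^2}\qquad\mbox{for all }|t|\leq10K .
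\end{equation}
\end{propo}

Assume \eqref{accurate}, with $R$ large. We call a quantity {\em negligible} if it is $O(R^{-m})$ for every $m$, uniformly in the state and in all positions. We write $A\approx B$ if $\|A-B\|$ is negligible, and $u\lesssim v$ if $u\leq v$ up to a negligible term. Polynomially many negligible terms have a negligible sum.

Let $\Lambda=[0]_{10K}$ and ${\cal T}=\{t:|t|\leq10K,\ t_2\geq0\}$. Put
\[
 \ell=R^{1/2},\qquad\beta=R^3,\qquad f(y)=\exp\big(-\max(|y|-3KR,0)/\ell\big),\qquad f_a=f(y_a).
\]
The weights vary slowly: $f_a\leq e^{|a-b|/\ell}f_b$. Define
\[
 G=\sum_{a\in\Lambda}f_a\psi_a^*\psi_a+\sum_{t\in{\cal T}}n_t,\qquad
 \rho(A)=\frac{\tau(e^{-\beta G}A)}{\tau(e^{-\beta G})}.
\]
All terms of $G$ are positive. For a union of blocks $S$, let $G_S$ be the sum of the terms with $a\in S$ or $[t]\subset S$. The operator $G$ lies in the Clifford algebra generated by $M=O(K^2R^2)$ real linear combinations of the $\gamma_a$. It therefore has finite spectrum, and each of its nonzero spectral projections has trace at least $2^{-M}$.

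\subsection{The cold edge}

Let $B_m$ be the union of the blocks $[t]$ with $|t_1|\leq m$ and $-m\leq t_2\leq5K+m$. The rectangle $B_K$ contains the place where the upper slope of $f$ crosses the line $x=0$.

\begin{propo}\label{propocold}
We have $\rho(G_{B_K})\approx0$.
\end{propo}

\proof
The argument is a many-body form of the Caccioppoli and Agmon estimates for elliptic equations. We bound the energy in a rectangle by the energy near its boundary, with a constant independent of $R$.

{\em Step 1: the energy is low.} The least eigenvalue of $G$ is at most $\omega(G)$, which is negligible by \eqref{accurate}. So $\tau(e^{-\beta G})\geq2^{-M-1}$. With $E=R^{-1/2}$ we have $Ge^{-\beta G}\leq Ee^{-\beta G}+\|G\|e^{-\beta E}$, and $\beta E=R^{5/2}$ is much larger than $M$. Since $\tau$ is a trace, for $0\leq Q\leq1$ the number $\rho(QG)$ is real and
\begin{equation}\label{low}
 \rho(QG)\lesssim R^{-1/2}\rho(Q).
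\end{equation}

{\em Step 2: excitations cost energy.} For every block $[t]\subset B_{2K}$ there is a positive contraction $Z_t$ with
\begin{equation}\label{Z}
 \psi_aZ_t\approx0\quad(a\in[t]_3),\qquad 1-Z_t\leq G_{[t]_5}.
\end{equation}
If $t_2\leq K$, then $f=1$ on $[t]_4$, and $Z_t=F_{[t]_4}$ works by Proposition \ref{propoF}(1,2). If $t_2>K$, take $Z_t=p_{[t]_5}$. All the blocks of $[t]_5$ are indexed by ${\cal T}$, which gives the inequality in \eqref{Z}, and also $Z_t\Omega\approx\Omega$. For $a\in[t]_3$ we have $\psi_a^*\psi_a\approx A$ for some even $A\in\A_{[t]_4}$, and $Z_tAZ_t=\varphi(A)Z_t$ by \eqref{range}. Taking the expectation in $\Omega$ gives $\varphi(A)\approx\omega(A)\approx0$. Hence $\psi_aZ_t\approx0$.

If $W$ is a contraction with $WZ_t\approx0$, then $\|W\|_\rho^2\lesssim\|1-Z_t\|_\rho^2\leq\rho(G_{[t]_5})$. We apply this twice. First, $W=(1-F_{[t]})^{1/2}$ qualifies, because $\|WZ_t\|^2\leq\|Z_tN_{[t]}Z_t\|$. Second, let $t\in{\cal T}$. By \eqref{accurate} and Proposition \ref{propoF}(4),
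\begin{equation}\label{nF}
 n_tF_Y\approx0\qquad\mbox{whenever }[t]_2\subset Y .
\end{equation}
For any finite $B$, Proposition \ref{propoF}(2) and \eqref{Z} give $\psi_aF_BZ_t\approx0$ for $a\in[t]_2$. So $(1-F_{[t]_2})F_BZ_t\approx0$, and by \eqref{nF} the operator $W=n_tF_B$ qualifies too. We have shown
\begin{equation}\label{cost}
 \rho(1-F_{[t]})\lesssim\rho(G_{[t]_5}),\qquad \|n_tF_B\|_\rho^2\lesssim\rho(G_{[t]_5}).
\end{equation}

{\em Step 3: iteration.} Let ${\cal E}_m=\rho(G_{B_m})$. Fix $m$ with $K+7\leq m\leq2K-7$, and put $B=B_m$, $F=F_B$ and $Q=1-F$. By Proposition \ref{propoF}(1) and \eqref{cost},
\begin{equation}\label{rhoQ}
 \rho(Q)\lesssim121\,{\cal E}_{m+5}.
\end{equation}
We now bound $\rho(QG)$ from below, term by term. Let $w_a=\|\psi_a\|_\rho$. The two forms of Proposition \ref{propoF}(2) give
\[
 {\rm Re}\,\rho(Q\psi_a^*\psi_a)\geq w_a^2-w_a\sum_{b\notin B}|P_{ab}|w_b,\qquad
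 {\rm Re}\,\rho(Q\psi_a^*\psi_a)\geq-w_a\sum_{b\in B}|P_{ab}|w_b .
\]
In the second we dropped $\rho(\psi_a^*Q\psi_a)\geq0$. Use the first for $a\in B$ and the second for $a\notin B$. The quadratic terms of $G$ then contribute at least
\[
 \sum_{a\in B}f_aw_a^2-\sum_{a\in B,\,b\notin B}(f_a+f_b)|P_{ab}|w_aw_b .
\]
Pairs with $|a-b|>R$ are negligible in total. The other pairs lie in $B_{m+1}\setminus B_{m-1}$, and they satisfy $(f_a+f_b)w_aw_b\leq e^{|a-b|/\ell}(f_aw_a^2+f_bw_b^2)$. By \eqref{decay} the double sum is $\lesssim C({\cal E}_{m+1}-{\cal E}_{m-1})$.

For the terms $n_t$ there are three cases. If $[t]\subset B_{m-2}$, then $Qn_t\approx n_t$ by \eqref{nF}. If $[t]\not\subset B_{m+2}$, then $[Q,n_t]\approx0$ by Proposition \ref{propoF}(3), so $\rho(Qn_t)\approx\rho(n_tQn_t)\geq0$. In the remaining case \eqref{cost} gives
\[
 -{\rm Re}\,\rho(Qn_t)\leq\|n_tF\|_\rho\|n_t\|_\rho\lesssim\rho(G_{[t]_5}),
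\]
and $[t]_5\subset B_{m+7}\setminus B_{m-7}$. Inserting all this and \eqref{rhoQ} into \eqref{low}, we get
\[
 {\cal E}_{m-7}\lesssim C({\cal E}_{m+7}-{\cal E}_{m-7})+121R^{-1/2}{\cal E}_{m+7}.
\]
For large $R$ this yields ${\cal E}_{m-7}\lesssim q\,{\cal E}_{m+7}$, with $q=(C+\frac12)/(C+1)<1$ independent of $R$. Therefore ${\cal E}_K\lesssim q^{\lfloor K/14\rfloor}\|G\|$, which is negligible.
\eproof

\subsection{The warm edge}

Although $\rho$ is not Gaussian, its two-point function on the lower slope is locally thermal. Let $\Gamma_{ba}=\rho(\psi_a^*\psi_b)$, so that $0\leq\Gamma\leq P$, and let $n_F(s)=1/(1+e^s)$.

\begin{propo}\label{propowarm}
Suppose that $|x_b|\leq R$, $y_b<-KR$ and $f_b\geq R^{-4}$. Then for all $a$,
\[
 |\Gamma_{ba}-n_F(\beta f_b)P_{ba}|\lesssim C\ell^{-1/2}e^{-\beta f_b/4}.
\]
\end{propo}

\proof
Give $\A$ the inner product $(A,B)=\rho(A^*B+BA^*)$, and let ${\cal L}A=[A,G]$. If $G=\sum_ig_iE_i$ is the spectral decomposition, the spaces $E_i\A E_j$ are mutually orthogonal and ${\cal L}$ acts on them as $g_j-g_i$. On such a space, $\rho(A^*B)$ and $\rho(BA^*)$ are in the ratio $e^{-\beta g_j}:e^{-\beta g_i}$. Hence ${\cal L}$ is self-adjoint and
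\[
 \Gamma_{ba}=(\psi_a,n_F(\beta{\cal L})\psi_b),\qquad(\psi_a,\psi_b)=P_{ba}.
\]
Put $\lambda=f_b$. For any label $a$,
\[
 ({\cal L}-\lambda)\psi_a=\sum_{a'}P_{aa'}\big(f_{a'}1_\Lambda(a')-\lambda\big)\psi_{a'}+\sum_{t\in{\cal T}}[\psi_a,n_t].
\]
Apply this $m$ times, starting from $\psi_b$, with $m$ fixed. The point $b$ is at distance more than $2R$ from the complement of $\Lambda$ and from the supports of the $n_t$, $t\in{\cal T}$. The norm of ${\cal L}$ is polynomial in $R$. So by \eqref{decay} and \eqref{comm}, dropping the commutators and the factor $1_\Lambda$ makes a negligible change. What remains is a sum over paths of $m$ steps from $b$. A path of total length $s$ has weight at most $C^me^{-\mu s}\big(\lambda\frac s\ell e^{s/\ell}\big)^m$. Thus
\[
 \|({\cal L}-\lambda)^m\psi_b\|\lesssim C_m(\lambda/\ell)^m .
\]
The spectral measure of ${\cal L}$ in the vector $\psi_b$ has total mass at most $1$. By Chebyshev's inequality and $\lambda\geq R^{-4}$, its mass outside the window $|E-\lambda|\leq\lambda\ell^{-1/2}$ is $O(\ell^{-m})$ for every $m$, hence negligible. Inside the window,
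\[
 |n_F(\beta E)-n_F(\beta\lambda)|\leq\beta\lambda\ell^{-1/2}e^{-\beta\lambda/2}\leq C\ell^{-1/2}e^{-\beta\lambda/4}.
\]
The Cauchy--Schwarz inequality concludes the proof.
\eproof

We combine the two edges into one estimate. Define
\[
 \sigma(y)=n_F(\beta f(y))\,1_{y<0},\qquad g=f^2\sigma,\qquad
 r=\ell^{-1/2}f^2e^{-\beta f/4}+\min(f,R^{-4})^2 .
\]
For $|x_b|\leq R$ and all $a$ we claim that
\begin{equation}\label{local}
 f_b^2\,|\Gamma_{ba}-\sigma(y_b)P_{ba}|\leq C\,r(y_b).
\end{equation}
This is trivial if $f_b<R^{-4}$. Otherwise $|y_b|\leq4KR$, and $r(y_b)\geq R^{-8}$ absorbs negligible terms. If $y_b<-KR$, use Proposition \ref{propowarm}. If $y_b\geq-KR$, then $b\in B_K$, so $|\Gamma_{ba}|\leq\|\psi_b\|_\rho\approx0$ by Proposition \ref{propocold}, and also $\sigma(y_b)\approx0$.

Since $f$ is a geometric sequence of ratio $e^{\pm1/\ell}$ on each slope, comparison with integrals gives
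\begin{equation}\label{sums}
 \sum_yr(y)\leq\frac{C\ell^{1/2}}{\beta^2},\qquad\sum_yg(y)\leq\frac{C\ell}{\beta^2},\qquad
 \sum_y|g(y+1)-g(y)|\leq\frac C{\beta^2}.
\end{equation}

\subsection{The energy current}

Write $G=G_++G_-$, where $G_+$ and $G_-$ contain the terms in the half-planes $x\geq0$ and $x<0$. The energy current through the line $x=0$ is $J=\rho(i[G_+,G_-])$. As $\rho$ is a Gibbs state for $G$,
\begin{equation}\label{zero}
 J=\rho(i[G,G_-])=0 .
\end{equation}
We now evaluate $J$ term by term.

The $n_t$ commute with each other. Consider $n_t$ and $f_a\psi_a^*\psi_a$ on opposite sides of the line. Their commutator is negligible unless $a\in[t]_2$, which forces $|t_1|\leq2$. In that case either $[t]\subset B_K$ and $\|n_t\|_\rho\approx0$, or $t_2>6K$ and $f_a\approx0$. So only the quadratic terms contribute:
\[
 J\approx\sum_{x_a\geq0,\;x_b<0}f_af_b\,j_{ab},\qquad
 j_{ab}=\rho\big(i[\psi_a^*\psi_a,\psi_b^*\psi_b]\big)=i(P_{ab}\Gamma_{ba}-P_{ba}\Gamma_{ab}).
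\]
We have extended the sum beyond $\Lambda$, at a negligible cost by the decay of $P$ and $f$. Here and below, the terms with $|x_b|>R$ are also negligible, so \eqref{local} applies to all the terms that matter.

Write $f_af_b=\frac12(f_a^2+f_b^2)-\frac12(f_a-f_b)^2$. We have $(f_a-f_b)^2\leq\ell^{-2}|a-b|^2e^{2|a-b|/\ell}f_b^2$. By \eqref{local} and \eqref{sums}, the second part contributes $O(\ell^{-2}\sum_y(g+r))=O(\ell^{-1}\beta^{-2})$.

For the first part, note that $j_{ab}=\Tr\big(\Gamma\,i[P1_aP,P1_bP]\big)$, where $1_a$ projects on the label $a$. The sum of these commutators with weights $f_a^2+f_b^2$ converges in trace norm to
\[
 i[P(1-\theta)f^2P,P\theta P]+i[P(1-\theta)P,P\theta f^2P]=i[Pf^2P,P\theta P]=\sum_k\delta_k{\cal K}_k ,
\]
where $\delta_k=f(k)^2-f(k-1)^2$. Therefore
\[
 J=\frac12\sum_k\delta_k\sum_{a,b}({\cal K}_k)_{ab}\Gamma_{ba}+O(\ell^{-1}\beta^{-2}).
\]
We have $|\delta_k|\leq C\ell^{-1}f(k)^2\leq C\ell^{-1}e^{2|b-z_k|/\ell}f_b^2$. By \eqref{kernel} and \eqref{local}, replacing $\Gamma_{ba}$ with $\sigma(y_b)P_{ba}$ costs $O(\ell^{-1}\sum_yr)=O(\ell^{-1/2}\beta^{-2})$. As $P{\cal K}_k={\cal K}_k$, the inner sum becomes $\sum_b({\cal K}_k)_{bb}\,\sigma(y_b)$. Next, for any integer $s$, \eqref{sums} gives
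\[
 \sum_kf(k)^2|\sigma(k+s)-\sigma(k)|\leq\sum_k|g(k+s)-g(k)|+(e^{2|s|/\ell}-1)\sum_kg(k)
 \leq\frac{C|s|e^{2|s|/\ell}}{\beta^2}.
\]
So by \eqref{kernel}, replacing $\sigma(y_b)$ with $\sigma(k)$ costs $O(\ell^{-1}\beta^{-2})$. Using $\Tr\,{\cal K}_k=\nu/2\pi$, we arrive at
\[
 J=\frac\nu{4\pi}\sum_{k<0}\delta_k\,n_F(\beta f(k))+O(\ell^{-1/2}\beta^{-2}).
\]
This is a Riemann sum for $\int_0^\infty n_F(\beta s)\,d(s^2)=\pi^2/(6\beta^2)$, with error $O(\ell^{-1}\beta^{-2})$. Hence
\begin{equation}\label{BD}
 J=\frac{\pi\nu}{24\beta^2}+O(\ell^{-1/2}\beta^{-2}).
\end{equation}
The leading term is the current of \cite{BD} for central charge $\nu/2$, with $T_l=1/\beta$ and $T_r=0$. For $\nu\neq0$ and $R$ large, \eqref{BD} contradicts \eqref{zero}. This proves Proposition \ref{proponogo}.
\eproof

\section{Reduction of the error}\label{sectreduce}

We now replace \eqref{accurate} by a condition independent of $R$. The method is a Newton iteration, in the spirit of those used to prove stability of gapped phases \cite{BHM}. Say that a state of range $R$, with its projections, is {\em $(L,\eta)$-accurate} if $\|n_t\Omega\|\leq\eta$ for every block $[t]\subset[-L,L)^2$.

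\begin{propo}\label{proponewton}
There is an absolute constant $C_0\geq1$ with the following property. Suppose that $25R^2\ep_R\leq\eta^2\leq1$ and that there is an $(L,\eta)$-accurate state of range $R$. Then there is an $(L-8R,C_0\eta^2)$-accurate state of range $2^{12}R$.
\end{propo}

\proof
All implied constants in this proof are absolute, and only blocks inside $[-L,L)^2$ are used. Let $\tilde F_t\in\A_{[t]_3}$ be the approximation of $F_{[t]_2}$ from Proposition \ref{propoF}(3). By parts (1) and (4),
\[
 \|n_t\tilde F_t\|\leq3\eta,\qquad\|\tilde F_t\Omega-\Omega\|\leq\eta^2 .
\]
If $|t-u|>6$, the sets $[t]_3$ and $[u]_3$ are disjoint, so
\begin{equation}\label{cluster}
 n_tn_u\Omega=(n_t\tilde F_t)(n_u\tilde F_u)\Omega+O(\eta^2)=O(\eta^2).
\end{equation}

Order the blocks lexicographically. Let $q_t$ be the product of the $1-n_u$ over $u<t$ with $|u-t|\leq6$, and set
\[
 X_t=q_tn_t\tilde F_t\in\A_{[t]_7}.
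\]
This operator is even, and it satisfies
\[
 \|X_t\|\leq3\eta,\qquad X_t\Omega=q_tn_t\Omega+O(\eta^2),\qquad
 X_t^*\Omega=(\tilde F_tn_t)\,q_t\,n_t\Omega=O(\eta^2).
\]
Let $V$ be the product of the unitaries $\exp(X_t-X_t^*)$, arranged in $15^2$ layers according to $t$ modulo $15$. Within a layer the supports are disjoint. Conjugation by $V$ or $V^*$ thus enlarges supports by at most $15^3R$. The state $\varphi(V^*\cdot V)$, with projections $Vp_rV^*$, has range $2^{12}R$.

Fix $s$ with $[s]_8\subset[-L,L)^2$, and let $S=\{t:|t-s|\leq8\}$. Only a bounded number of gates enter $Vn_sV^*$, and $X_t$ commutes with $n_s$ unless $t\in S$. Expanding the gates to first order,
\[
 Vn_sV^*\Omega=n_s\Omega+\sum_{t\in S}[X_t-X_t^*,n_s]\Omega+O(\eta^2)
 =n_s\Omega-\sum_{t\in S}n_sn_tq_t\Omega+O(\eta^2).
\]
Let $q_t'$ be the product of the $1-n_u$ over $u<t$ with $u\in S$. A factor present in only one of $q_t$ and $q_t'$ has $|u-t|>6$ or $|u-s|>8$. By \eqref{cluster} we may therefore replace $q_t$ with $q_t'$, at a cost $O(\eta^2)$. The sum then telescopes:
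\[
 n_s\sum_{t\in S}n_tq_t'=n_s\Big(1-\prod_{u\in S}(1-n_u)\Big)=n_s .
\]
Hence $Vn_sV^*\Omega=O(\eta^2)$. A block of side $2^{12}R$ is a union of $2^{24}$ old blocks, and its error is at most the sum of their errors.
\eproof

\begin{propo}\label{propolocal}
Let $\eta_0=1/(eC_0)$. For $R$ large enough, no state of range $R$ is $(R(\log R)^{27},\eta_0)$-accurate.
\end{propo}

\proof
Suppose that one is. Choose $j$ with $2(\log R)^2\leq2^j<4(\log R)^2$, and apply Proposition \ref{proponewton} $j$ times. After $i$ steps the range is $R_i=2^{12i}R$ and the error is $\eta_i=e^{-2^i}/C_0$. The hypothesis $25R_i^2\ep_{R_i}\leq\eta_i^2$ holds at each step for large $R$, because $\eta_i\geq e^{-4(\log R)^2}/C_0$.

At the end $R_j=O(R(\log R)^{24})$, so $\eta_j\leq e^{-(\log R_j)^2}$. The half-side of the accurate square is at least $R(\log R)^{27}-R_j$, which exceeds $(10\lceil(\log R_j)^2\rceil+1)R_j$. This contradicts Proposition \ref{proponogo} for the range $R_j$.
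\eproof

\section{Residual energy and fidelity}\label{sectbounds}

The energy density of a state above the ground state is
\[
 e(\varphi)=\liminf_{L\to\infty}\frac{\varphi(H_X)-\omega(H_X)}{|X|},\qquad X=[-L,L)^2 .
\]
It controls the density of quasi-particles. Indeed, insert $\gamma_a=\psi_a+\psi_a^*$ into $H_X$ and use $\bar PhP=0$ and \eqref{decay}. Up to boundary terms of norm $O(L)$,
\[
 H_X-\omega(H_X)=\sum_{a,b\in X}(hP)_{ab}\psi_a^*\psi_b,\qquad N_X=\sum_{a,b\in X}P_{ab}\psi_a^*\psi_b .
\]
Since $hP-\Delta P$ is a positive matrix, we obtain
\begin{equation}\label{gap}
 e(\varphi)\geq\Delta\liminf_{L\to\infty}\varphi(N_X)/|X| .
\end{equation}
For density matrices we use the fidelity $\|\sqrt{\rho_1}\sqrt{\rho_2}\|_1^2$. The main result follows; \eqref{main} is the case $R=D$ of its second part.

\begin{propo}\label{propomain}
Let $\nu\neq0$. There are an absolute constant $\kappa>0$, and constants $R_0,c>0$ depending only on $H$, such that every state $\varphi$ of range $R\geq2$ satisfies the following.

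(1) If $R\geq R_0$, then $\varphi(N_S)\geq\kappa$ for every square $S$ of side at least $3R(\log R)^{27}$.

(2) $e(\varphi)\geq cR^{-2}(\log R)^{-54}$.

(3) The fidelity between the restrictions of $\varphi$ and $\omega$ to any square of side $L$ is at most $2\exp\big(-cL^2R^{-2}(\log R)^{-54}\big)$.
\end{propo}

\proof
Since the range may be increased, we can assume throughout that $R\geq R_0$, with $R_0$ large. Let $\vartheta=1-\eta_0^2/4$. Apply Proposition \ref{propolocal} with the origin at the centre of $S$. It gives a block with $[t]_3\subset S$ and $\|p_{[t]}\Omega\|^2\leq1-\eta_0^2$. Put $p=p_{[t]}$ and $F=F_{[t]_2}$. By Proposition \ref{propoF}(4), $\|pF\|\leq\vartheta$. Therefore
\[
 1=\|p\|_\varphi\leq\|pF\|+\|1-F\|_\varphi\leq\vartheta+\varphi(N_S)^{1/2}.
\]
This proves (1), with $\kappa=\eta_0^4/16$. Tiling the plane with such squares and using \eqref{gap} proves (2).

For (3), place $M$ disjoint such squares in the square of side $L$. We can take $M\geq cL^2R^{-2}(\log R)^{-54}$ unless none fits, and in that case the claim is trivial for small $c$. Let $p_i$ and $F_i=F_{Y_i}$ be the operators found above in the $i$-th square. Write $p_I=\prod_{j\in I}p_j$, and let $u_m$ be the maximum of $\|p_I\Omega\|$ over $|I|=m$. For $i\notin I$, Proposition \ref{propoF}(1) gives
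\[
 \|p_ip_I\Omega\|\leq\|p_iF_i\|\,\|p_I\Omega\|+\|(1-F_i)p_I\Omega\|
 \leq\vartheta\|p_I\Omega\|+\sum_{a\in Y_i}\|\psi_ap_I\Omega\| .
\]
By \eqref{comm} we have $\psi_ap_I\Omega=\sum_{j\in I}[\psi_a,p_j]\,p_{I\setminus\{j\}}\Omega$. The $p_j$ have disjoint supports, at distance at least $R$ from $Y_i$. Hence
\[
 u_{m+1}\leq\vartheta u_m+CR^2e^{-\mu R/2}u_{m-1},\qquad u_0=1,\quad u_1\leq\vartheta .
\]
For large $R$, induction gives $u_m\leq(\frac{1+\vartheta}2)^m$. The product of all $M$ projections has expectation $1$ in $\varphi$ and $u_M^2$ in $\omega$. Fidelity cannot decrease under a measurement, so it is at most $u_M^2$.
\eproof

\begin{propo}\label{propotime}
Let $\nu\neq0$. Let $\varphi_t$ be obtained from a pure product state of definite on-site parities by evolving for a time $t\geq2$ with an even, piecewise continuous, time-dependent interaction of bounded strength and range. Then $e(\varphi_t)\geq c\,t^{-2}(\log t)^{-56}$, where $c$ depends only on $H$ and on these two bounds.
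\end{propo}

\proof
We use two known facts. By the Lieb--Robinson bound \cite{NSY}, the state on a square of side $L$ changes by at most $\delta$ if the evolution is restricted to the concentric square of side $L+O(t+\log(L/\delta))$. By the block decomposition of \cite{HHKL}, the evolution on a square of side $L$ is within $\delta$, in norm, of a product of $O(t)$ layers of even unitaries on disjoint sets of diameter $O(\log(Lt/\delta))$.

Take $\delta=t^{-10}$ and $R=\lceil Ct\log t\rceil$. For large $t$, and for every square $S$ of side $\lceil3R(\log R)^{27}\rceil$, the restriction of $\varphi_t$ to $S^{+R}$ is then within $O(\delta)$ of that of a state of range $R$. The operator $N_S$ has norm $O(t^3)$ and is exponentially close to $\A_{S^{+R}}$. So Proposition \ref{propomain}(1) gives $\varphi_t(N_S)\geq\kappa/2$, and \eqref{gap} applies. Bounded values of $t$ are covered by continuing the evolution with zero interaction.
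\eproof

The exponent $2$ cannot be improved in either of these bounds on the energy density.

\begin{propo}\label{propoupper}
Suppose that $H$ is translation invariant and conserves charge. For every $D\geq1$ there is a nearest-neighbour circuit of depth at most $D$ which, from a product state and without ancillas, prepares a state with $e(\varphi)\leq C/D^2$.
\end{propo}

The proof is given in Appendix \ref{appcircuit}.

\begin{rema}
A fixed number of ancillas per site may be included in $H$ as trivial bands, so that an ancilla not returned to its ground state costs energy. Some such condition is needed. The stack of $\omega$ and its complex conjugate is in the trivial phase, so the obstruction disappears if the second layer may be discarded. In particular, the vanishing of correlations outside a light cone cannot by itself imply \eqref{main}.
\end{rema}

\section{Conclusion and discussion}\label{sectdisc}

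We have shown that the energy density left by the best circuit of depth $D$ in a periodic Chern insulator is $D^{-2}$, up to logarithms. The lower bound holds for every gapped finite-range free-fermion Hamiltonian with nonzero Chern number, with or without disorder or charge conservation. Interacting gates, symmetry-breaking gates and commuting-projector initial states therefore gain at most a logarithmic factor over the Gaussian circuits of the appendix.

We have not removed the logarithms, and we expect that for circuits the true order is exactly $D^{-2}$. They arise because the temperature must overcome the entropy of a light cone. The finite dimension of the sites is used at the same point. This is consistent with the work of Jones, Sopenko and Thorngren \cite{JST}, who find commuting Hamiltonians in chiral phases when the sites are infinite-dimensional. We have also not treated interacting target Hamiltonians, for which Proposition \ref{propowarm} would need a replacement.

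\appendix

\section{Circuits with residual energy $D^{-2}$}\label{appcircuit}

We prove Proposition \ref{propoupper}. The construction truncates the renormalization circuit of Swingle and McGreevy \cite{SM}, with an accuracy that depends on the scale.

Here we use complex fermions, with $d$ orbitals per site. Let $\hat h$ be the one-particle Hamiltonian and ${\cal P}$ the projection on its $m$ filled bands. Since $\nu\neq0$, we have $0<m<d$. Let ${\cal P}_\infty$ fill the first $m$ orbitals at each site. Let ${\cal P}_j$ be a dilated copy of ${\cal P}$ on the sublattice $2^j\Z^2$, equal to ${\cal P}_\infty$ on the other sites.

With respect to a $2\times2$ unit cell, ${\cal P}_0={\cal P}$ and ${\cal P}_1$ are smooth maps from the torus to the Grassmannian of $4m$-planes in ${\mathbb C}^{4d}$. The real-space formula shows that they have the same Chern number. The Grassmannian is simply connected and its second homotopy group is $\Z$, detected by the Chern number. So the two maps are smoothly homotopic. Parallel transport along the homotopy, cut into short pieces, gives ${\cal P}_0=U{\cal P}_1U^*$, where $U$ is a finite product of factors $e^{iA}$. Each $A$ is self-adjoint and periodic, with a kernel decaying faster than any power. Let $U_j$ be the copy of $U$ on $2^j\Z^2$, extended by the identity. Then for every $J$,
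\[
 {\cal P}=U_0\cdots U_{J-1}\,{\cal P}_J\,U_{J-1}^*\cdots U_0^* .
\]

For $0<\delta<1$, the unitary $U$ is within $C\delta$ of a periodic Gaussian nearest-neighbour circuit of depth $O(\delta^{-2/3})$. To see this, truncate each $A$ at distance $s=\lceil\delta^{-1/100}\rceil$, at a cost $O(\delta)$. Split it according to displacement into $O(s^2)$ periodic terms, each acting on single sites or on disjoint pairs of sites. Their norms have a bounded sum, so the second-order Trotter formula with $O(\delta^{-1/2})$ steps has error $O(\delta)$. To exponentiate one term, divide its pairs into $O(s^2)$ classes with disjoint connecting paths, and bring each pair together and back by $O(s)$ swaps. The total depth is $O(\delta^{-1/2}s^5)$.

Let $W_j$ be this approximation of $U_j$, with $\delta_j=2^{-5(J-j)/4}$. A layer of gates on $2^j\Z^2$ costs $O(2^j)$ layers on $\Z^2$, again by swaps. So $W=W_0\cdots W_{J-1}$ has depth
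\[
 O\Big(\sum_{j<J}2^j\delta_j^{-2/3}\Big)=O(2^J).
\]
Let ${\cal P}'=W{\cal P}_\infty W^*$. Write ${\rm tr}$ for the trace per site of periodic operators, and $\|\cdot\|_2$ for the associated Hilbert--Schmidt norm. An operator $A$ supported on $2^j\Z^2$ has $\|A\|_2\leq\sqrt d\,2^{-j}\|A\|$. Hence
\[
 \|{\cal P}'-{\cal P}\|_2\leq\|{\cal P}_\infty-{\cal P}_J\|_2+2\sum_{j<J}\|W_j-U_j\|_2
 \leq C\Big(2^{-J}+\sum_{j<J}2^{-j}\delta_j\Big)\leq C2^{-J}.
\]
Since $\hat h=|\hat h|(1-2{\cal P})$, the state with Fermi projection ${\cal P}'$ has energy density
\[
 {\rm tr}\,\hat h({\cal P}'-{\cal P})={\rm tr}\,|\hat h|({\cal P}'-{\cal P})^2\leq C4^{-J}.
\]
Taking $2^J$ to be a small constant multiple of $D$, or $J=0$ when $D$ is small, completes the proof.
\eproof

\end{document}
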